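# The sharp Weinstock inequality for arbitrary Euclidean domains in dimension at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$ we determine the supremum of the first Steklov eigenvalue among domains in $\mathbb R^d$ of given boundary area. The supremum is not attained. Every maximizing sequence converges to a ball, and its boundary measures converge to the area measure of the sphere plus an explicit density on a smaller concentric ball. This solves Open Problem 2 of Girouard and Polterovich in all remaining dimensions. We also find the sharp constant for the volume–perimeter normalization when $3\le d\le 6$, answering a question of Vinokurov.

## 1. Introduction

A *domain* is a bounded connected open set $\Omega\subset\mathbb R^d$ with Lipschitz boundary. Its first nonzero Steklov eigenvalue is
$$\sigma_1(\Omega)=\min\Big\{\int_\Omega|\nabla u|^2:\ u\in H^1(\Omega),\ \int_{\partial\Omega}u=0,\ \int_{\partial\Omega}u^2=1\Big\}.$$
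Girouard and Polterovich [GP, Open Problem 2] asked for the value of
$$\Sigma_d=\sup_\Omega\ \sigma_1(\Omega)\,|\partial\Omega|^{1/(d-1)},$$
and for the domain, or sequence of domains, that realizes it. Throughout we write
$$m=d-1,\qquad n=d-2,\qquad A_d=|\mathbb S^{d-1}|,\qquad r=|x|,\qquad \omega=x/|x|.$$

### Previous results

Balls give the value $A_d^{1/m}$. They are optimal among simply connected planar domains (Weinstock [Ws]). They are also optimal among convex domains (Bucur–Ferone–Nitsch–Trombetti [BFNT]), star-shaped mean-convex domains (Kwong–Wei [KW]) and outward-minimizing domains (Gao–Wei–Zhou [GWZ]).

For unrestricted domains, Colbois, El Soufi and Girouard [CEG] proved $\Sigma_d<\infty$. Girouard, Karpukhin and Lagacé [GKL] proved $\Sigma_2=8\pi$. For $d\ge3$, Fraser and Schoen [FS] showed that balls are not optimal even among contractible domains. They gave an explicit upper bound and left the sharp value open.

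Recently Vinokurov [V] proved, for $d\ge3$,
$$\sigma_1(\Omega)\,|\partial\Omega|<\frac mn A_d\,\Big(\frac{|\Omega|}{|B_1|}\Big)^{n/d}.\tag{1}$$
This is sharp for $d\ge7$ and not sharp for $3\le d\le6$. Combining (1) with Brock's inequality $\sigma_1^d|\Omega|\le|B_1|$ [Br] gives the best bounds on $\Sigma_d$ that I know of:
$$A_d<\Sigma_d^{\,m}\le \frac mnA_d .$$
As noted in [V], the value of $\Sigma_d$ was not known for any $d\ge3$.

### New results

For $3\le d\le 6$, let $\Phi$ be the solution of
$$\ddot\Phi+n\dot\Phi=m\sin\Phi\cos\Phi,\qquad e^{-t}\Phi(t)\to1\quad(t\to-\infty).$$
This is the profile of the rotationally symmetric harmonic map $\mathbb R^d\to\mathbb S^d$ studied by Jäger and Kaul [JK]. Let $t_1$ be the first zero of $\dot\Phi$ (see §2). Put
$$(s_0,c_0,v_0)=\begin{cases}(\sin\Phi(\tau),\cos\Phi(\tau),\dot\Phi(\tau)),\ \text{with a parameter }\tau<t_1,&3\le d\le6,\\ (1,0,0),&d\ge7,\end{cases}$$
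$$F(z)=\frac{(ms_0+c_0v_0)z+(s_0-c_0v_0)z^{-m}}d,\qquad G(z)=c_0-s_0v_0\frac{1-z^{-n}}n.\tag{2}$$
Consider the system
$$zF_z=RF,\qquad zG_z=RG,\qquad R\,(F^2+G^2-m)=(ms_0^2-v_0^2)\,z^{-n}.\tag{3}$$
The unknowns are $z>1$ and $R>0$, and also $\tau<t_1$ when $d\le6$.

**Theorem A.** *Let $d\ge3$. System (3) has exactly one solution. For this solution put*
$$P_d=A_d\,R^{d-1}\,\frac{F(z)^2+G(z)^2-1}{d-2}.$$
*Every domain $\Omega\subset\mathbb R^d$ satisfies*
$$\sigma_1(\Omega)^{d-1}|\partial\Omega|<P_d,$$
*and the constant is optimal, even among smooth domains. Thus $\Sigma_d=P_d^{1/(d-1)}$.*

For $d\ge7$ the system is algebraic:
$$F=\frac{mz+z^{-m}}d,\qquad R=\frac{m(z^d-1)}{mz^d+1},\qquad R(F^2-m)=mz^{-n}.$$
For orientation, a rough numerical solution, not used in any proof, gives $\Sigma_3\approx4.21$. The ball gives $3.54$, and the previous upper bound is $5.01$.

For the solution of (3), put $a=R/z$ and define
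$$\mu_*=\mathcal H^{d-1}|_{\partial B_R}+V\,dx,\qquad V=\frac{\mathbf 1_{B_a}}{r^2}\cdot\begin{cases}(\dot\Phi^2+m\sin^2\Phi)\big(\tau+\log\frac ra\big),&d\le6,\\ m,&d\ge7.\end{cases}$$

**Theorem B.** *Let $\Omega_j$ be domains with $\sigma_1(\Omega_j)=1$ and $|\partial\Omega_j|\to P_d$. After translations, $|\Omega_j\triangle B_R|\to0$, and $\mathcal H^{d-1}|_{\partial\Omega_j}\to\mu_*$ against bounded continuous functions.*

For a bounded open set $\Omega$ and a finite measure $\mu$ on $\overline\Omega$, let $\lambda_1(\Omega,\mu)$ be the largest $\lambda$ such that
$$\lambda\inf_{c\in\mathbb R}\int(u-c)^2d\mu\le\int_\Omega|\nabla u|^2\qquad\text{for all }u\in H^1(\Omega)\cap C(\overline\Omega).$$
Vinokurov [V, §1.1] asked whether, for $3\le d\le6$, the ball maximizes $\sup_\mu\lambda_1(\Omega,\mu)\mu(\overline\Omega)$ at fixed volume. It does.

**Theorem C.** *Let $3\le d\le6$. Let $\Omega$ be bounded and open with $|\Omega|=|B_1|$, and let $\mu\neq0$ be a finite nonatomic measure on $\overline\Omega$. Then*
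$$\lambda_1(\Omega,\mu)\,\mu(\overline\Omega)\le\frac mnA_d\sin^2\Phi(t_1).$$
*Equality holds for $\Omega=B_1$ and $d\mu=r^{-2}(\dot\Phi^2+m\sin^2\Phi)(t_1+\log r)\,dx$. The optimal constant in (1) in these dimensions is $\frac mnA_d\sin^2\Phi(t_1)$.*

### The idea and its sources

The starting point is the idea of Caroccia and Cristoferi [CC] that the limit of an energy measure is a free variable, constrained only from below. When sets converge in $L^1$, their perimeter measures can be made to exceed that of the limit set, by wriggling the boundary or by inserting tiny balls.

This suggests maximizing the mass of $\mu$ over pairs $(\Omega,\mu)$ with $\mu\ge\mathcal H^{d-1}|_{\partial\Omega}$ and $\lambda_1(\Omega,\mu)\ge1$. The one-sided constraint on $\mu$ is dual to an obstacle condition $|U|\ge1$ on a vector $U$ of test functions. The excess measure lives where $|U|=1$. Elsewhere, the perimeter with the nonnegative weight $|U|^2-1$ can be bounded below by a calibration. No theorem of [CC] is needed in the proofs.

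Several other ideas are borrowed:

- Centred radial test functions go back to Weinberger [Wb] and Brock [Br].
- The use of $x/|x|$ and Hardy's inequality for $d\ge7$ follows [V].
- Bounding eigenvalues by min–max families of maps is in the spirit of Karpukhin and Stern [KS].
- The perforation in §6 is a version of the constructions in [GHL, GKL].

For $d\ge7$, Section 4 is not needed.

## 2. A family of profiles

Dots denote derivatives in $t$.

### The core

Let $d\le6$. The origin is a saddle of the equation for $\Phi$, with exponents $1$ and $-m$, and $\Phi$ parametrizes a branch of its unstable manifold. The quantity $m\sin^2\Phi-\dot\Phi^2$ vanishes at $-\infty$ and has derivative $2n\dot\Phi^2$. It is therefore positive, and $0<\Phi<\pi$.

If $\dot\Phi$ never vanished, $\Phi$ would increase to an equilibrium with nonzero sine, that is, to $\pi/2$. This is impossible, because $n^2<4m$ makes that equilibrium a focus. So $t_1$ exists. Since $\frac{d}{dt}(e^{nt}\dot\Phi)=me^{nt}\sin\Phi\cos\Phi$, we have $\Phi(t_1)>\pi/2$.

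Set $\varphi_0(t)=\Phi(\min\{t,t_1\})$ if $d\le6$, and $\varphi_0\equiv\pi/2$ if $d\ge7$. Put
$$k_0=m\sin^2\varphi_0+\dot\varphi_0^2,\qquad H=m\sin^2\varphi_0-\dot\varphi_0^2 .$$
In both cases
$$H>0,\qquad \dot H=2n\dot\varphi_0^2,\qquad e^{n\tau}H(\tau)=n\int_{-\infty}^\tau k_0e^{nt}\,dt.\tag{4}$$

### The profiles

For each $\tau\in\mathbb R$ we define $C^1$ functions $\varphi(t)$ and $\rho(t)$. When $d\ge7$ we use only $\tau=0$. We write
$$f=\rho\sin\varphi,\quad g=\rho\cos\varphi,\quad v=\dot\varphi,\quad p=\dot\rho/\rho,\quad h=1-\rho^{-2},\quad k=v^2+m\sin^2\varphi .$$
For $t\le\tau$ let $\varphi=\varphi_0$ and $\rho=1$. For $t>\tau$ let
$$\ddot\rho+n\dot\rho=k\rho,\qquad\text{equivalently}\qquad \dot p+p^2+np=k.\tag{5}$$
If $d\ge7$ or $\tau\ge t_1$, keep $\varphi=\varphi_0$. Otherwise continue $\varphi$ by
$$\dot v+(n+2p)v=m\sin\varphi\cos\varphi\tag{6}$$
up to the first zero $\theta=\theta(\tau)\in(\tau,\infty]$ of $v$, and keep $\varphi$ constant afterwards. For $\tau\ge t_1$ we set $\theta=t_1$.

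Consider the case $d\le6$, $\tau<t_1$ more closely. For $t<\theta$ the equations read
$$\ddot f+n\dot f-mf=-kf\,\mathbf 1_{t<\tau},\qquad \ddot g+n\dot g=-kg\,\mathbf 1_{t<\tau}.\tag{7}$$
Hence $f=F(e^{t-\tau})$ and $g=G(e^{t-\tau})$ on $[\tau,\theta)$. When $d\ge7$, (7) and these formulas hold with $\theta=\infty$.

Still for $d\le 6$ and $\tau<t_1$, we have $0<v_0<\sqrt m\,s_0$. So $F>0$ on $[1,\infty)$ and $G$ is strictly decreasing. The explicit solution satisfies, for all $t>\tau$,
$$\frac d{dt}\big(e^{nt}\rho^2v\big)=me^{nt}fg .$$
Its angular velocity $v$ therefore has at most one zero in $(\tau,\infty)$. If $\theta<\infty$, then
$$g(\theta)<0,\qquad \varphi(\theta)\in(\pi/2,\pi),\qquad \dot v(\theta-)<0.$$
For very negative $\tau$ we have $c_0>s_0v_0/n$, so $g>0$ everywhere and $\theta=\infty$.

By the implicit function theorem, $\theta$ is smooth on the open set $J=\{\tau<t_1:\theta<\infty\}$, and $\theta\to t_1$ as $\tau\uparrow t_1$. Positivity of $v$ on a compact interval is an open condition, so $\theta:\mathbb R\to(-\infty,\infty]$ is continuous. Thus $\varphi,v,\rho,p$ are continuous in $(\tau,t)$.

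Finally, (7) shows that $e^{mt}(\dot f-f)$ is nonincreasing. It vanishes at $-\infty$, so
$$\dot f\le f\qquad(\tau<t_1,\ t<\theta).\tag{8}$$

**Lemma 1.** *Every profile has the following properties.*

*(a) For $t>\tau$ we have $0<p<1$ and*
$$Y:=\rho^2(m\sin^2\varphi-v^2-p^2-np)=H(\tau)e^{-n(t-\tau)},\qquad \dot p=\rho^{-2}Y+2v^2>0 .$$

*(b) The function $k$ is $C^1$ and $\dot k\le2k-2m\sin^4\varphi$. Moreover $\dot k\le0$ wherever $\varphi\ge\pi/2$.*

*(c) Wherever $\varphi<\pi/2$, we have $p\le\sin^2\varphi$ and $h\le\sin^2\varphi$.*

*Proof.* At each time either (6) holds or $v=0$. So (6) multiplied by $v$ always holds.

(a) This identity and (5) give $\dot Y=-nY$. Also $Y(\tau)=H(\tau)$. The formula for $\dot p$ is a rewriting of (5). Since $p(\tau)=0$, we get $p>0$. Since $Y>0$, we get $p^2+np<m$, so $p<1$.

(b) We have
$$\dot k=4mv\sin\varphi\cos\varphi-2(n+2p)v^2 .$$
This is continuous. It is nonpositive when $\varphi\ge\pi/2$, because $v\ge0$. Also
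$$\dot k-2k=-2m(v-\sin\varphi\cos\varphi)^2-2m\sin^4\varphi-4pv^2 .$$

(c) The claim is trivial for $t\le\tau$. Otherwise $d\le 6$, $\tau<t_1$ and $\tau<t<\theta$, so $0<g<1$ and $\dot g<0$. By (8), $p=(f\dot f+g\dot g)/\rho^2\le\sin^2\varphi$. Moreover $\sin^2\varphi=1-g^2/\rho^2\ge h$. ∎

For $t>\tau$ define
$$D=k-p^2-mph=\dot p-p(1-m\rho^{-2}).\tag{9}$$

**Lemma 2.** *The function $D$ has exactly one zero $T=T(\tau)$ in $(\tau,\infty)$. It is positive before $T$ and negative after $T$. Moreover $\dot D(T)<0$ and $\rho(T)^2>m$, and $T$ depends continuously on $\tau$.*

*Proof.* We have $D(\tau+)=k_0(\tau)>0$. Since $p$ is positive and increasing, $\rho\to\infty$. If $D$ stayed positive, then eventually $\dot p>p/2$, contradicting $p<1$. So $D$ has a zero.

At any zero put $y=m\rho^{-2}$. Then $0<\dot p=p(1-y)$, so $y<1$. We have
$$\dot D=\dot k-(2p+mh)\dot p-2p^2y .$$
This is negative if $\varphi\ge\pi/2$. If $\varphi<\pi/2$, use $k=p^2+mph$ and Lemma 1(b),(c) to get
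$$\dot D\le mph(1+y)-2m\sin^4\varphi<0 .$$
Every zero is thus a strict downward crossing. This gives uniqueness and continuity. ∎

## 3. The calibration

For each profile put
$$R_\tau=p(T)\in(0,1),\qquad r=R_\tau e^{t-T},\qquad a_\tau=R_\tau e^{\tau-T}.$$
Define $U_\tau:\mathbb R^d\to\mathbb R^{d+1}$ by
$$U_\tau(x)=\big(f(t)\,\omega,\ g(t)\big)\quad(r\le R_\tau),\qquad U_\tau(x)=e^{r-R_\tau}U_\tau(R_\tau\omega)\quad(r>R_\tau).$$
Then $|U_\tau|\ge1$, with equality on $B_{a_\tau}$. For $d\le6$ the map is locally Lipschitz in $x$ and jointly continuous in $(\tau,x)$. For $d\ge7$ it equals $(\omega,0)$ near the origin and belongs to $H^1_{\rm loc}$. Set
$$X_\tau=(|U_\tau|^2-1)\,\omega,\qquad L_\tau=|\nabla U_\tau|^2-\operatorname{div}X_\tau .$$
The field $X_\tau$ is locally Lipschitz.

**Proposition 3.** *We have $L_\tau>0$ for $0<r<R_\tau$, and $L_\tau\le-(1-R_\tau^2/r^2)$ for $r>R_\tau$. Moreover*
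$$\int_{B_{R_\tau}}L_\tau=A_dM(\tau),\qquad M(\tau):=R_\tau^m+\frac{a_\tau^nH(\tau)}n=\Big(p^m+\frac{p^nY}n\Big)\Big|_{t=T}.\tag{10}$$

*Proof.* We drop the subscript $\tau$. For $r<R$ we have $|\nabla U|^2=(\partial_r\rho)^2+\rho^2k/r^2$. Hence
$$L=(\partial_r\rho-\rho)^2+\frac{\rho^2}{r^2}E,\qquad E:=k-r^2-mrh.\tag{11}$$
Note that $E(T)=D(T)=0$. We show that $\dot E<0$ at every zero $t\le T$ of $E$. This implies $E>0$ on $(-\infty,T)$.

Since $\dot h\ge0$, we have $\dot E\le\dot k-2r^2-mrh$. This is negative if $\varphi\ge\pi/2$.

Suppose $\varphi<\pi/2$. By Lemma 1(b), $k/r^2$ is nonincreasing. At a zero of $E$ we therefore have
$$1+\frac{mh}r=\frac k{r^2}\ge\frac{k(T)}{R^2}=1+\frac{mh(T)}R>m,$$
where we used $\rho(T)^2>m$ and $R<1$. Hence $r<mh/(m-1)\le2h$. Lemma 1(b),(c) now give
$$\dot E\le mrh-2m\sin^4\varphi<2m(h^2-\sin^4\varphi)\le0 .$$

For $r>R$, write $\rho=|U|$ and $h=1-\rho^{-2}$. There $\partial_r\rho=\rho$, and
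$$L=\frac{\rho^2}{r^2}\big(m\sin^2\varphi(T)-r^2-mrh\big).$$
Since $m\sin^2\varphi(T)\le k(T)=R^2+mRh(T)\le R^2+mrh$, the stated bound follows.

It remains to integrate. By (4), $\int_{B_a}|\nabla U|^2=A_da^nH(\tau)/n$. By (5),
$$\int_{B_R\setminus B_a}|\nabla U|^2=A_d\int_\tau^T(\dot\rho^2+k\rho^2)r^n\,dt=A_d\big[r^n\rho\dot\rho\big]_\tau^T=A_dR^m\rho(T)^2 .$$
Subtracting the flux $A_dR^m(\rho(T)^2-1)$ of $X$ gives (10). ∎

## 4. The maximum of $M$ for $3\le d\le6$

**Proposition 4.** *There is exactly one $\tau_*$ with $T(\tau_*)=\theta(\tau_*)$, and $\tau_*<t_1$. The continuous function $M$ is strictly increasing on $(-\infty,\tau_*]$, strictly decreasing on $[\tau_*,t_1]$, and constant on $[t_1,\infty)$.*

*Proof.* Let $\delta$ denote $\partial/\partial\tau$ at fixed $t$. Primes denote total derivatives in $\tau$ along the curve $t=\theta(\tau)$ or $t=T(\tau)$, as specified. Put $z=e^{t-\tau}$ and $\kappa=k_0(\tau)z^{-n}>0$. By (4) and Lemma 1(a), $\delta Y=n\kappa$.

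Let $\tau<t_1$. Differentiate the $C^1$ matching conditions at $t=\tau$ and use (7). This gives, at $t=\tau$,
$$\delta f=\delta g=0,\qquad \delta\dot f=-k_0(\tau)s_0,\qquad\delta\dot g=-k_0(\tau)c_0 .$$
So for $\tau\le t\le\theta$,
$$\delta f=-\kappa s_0\frac{z^m-z^{-1}}d,\qquad \delta g=-\kappa c_0\frac{z^n-1}n,\tag{12}$$
$$f\,\delta\dot f-\dot f\,\delta f=-\kappa s_0^2,\qquad g\,\delta\dot g-\dot g\,\delta g=-\kappa c_0^2.\tag{13}$$
Adding the identities (13) and passing to polar coordinates gives
$$\rho^2(\delta p-2v\,\delta\varphi)=-\kappa\qquad(\tau\le t\le\theta).\tag{14}$$

**Step 1: existence and uniqueness of $\tau_*$.** In this step $\tau\in J$, and everything is evaluated at $t=\theta(\tau)$. There $v=0$ and $\dot f/f=\dot g/g=p$. Put
$$\Gamma=\frac{\rho^2D}p=\frac Yp+m-\rho^2 .$$
By Lemma 2, $\Gamma$ has the sign of $T-\theta$. We claim that $\Gamma'>0$.

Let $\alpha=s_0^2/f^2$, $\gamma=c_0^2/g^2$ and $b=p^2+np\in(0,m)$. Differentiating $\dot f/f=\dot g/g=p$ with (7) and (13) gives
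$$p'=-\kappa\alpha+(m-b)\theta'=-\kappa\gamma-b\theta' .$$
Hence
$$\theta'=\frac{\kappa(\alpha-\gamma)}m\le\frac{\kappa\alpha}m,\qquad -p'=\frac{\kappa\,(b\alpha+(m-b)\gamma)}m\ge\frac{\kappa b\alpha}m>0 .$$
By (14) and $Y=\rho^2\dot p$, we have $Y'=n(\kappa-Y\theta')=-n\rho^2p'$. Therefore
$$(Y/p)'\ge n(p+n)\,\rho^2\kappa\alpha/m.\tag{15}$$

Next we show $f\delta f+g\delta g\le0$. If $c_0\le0$, this follows from (12) and $g<0$.

Suppose $c_0>0$. By (8), $s_0-c_0v_0\ge0$. Formula (2) then shows that $\dot f/f$ is nondecreasing on $[\tau,\theta]$, with initial value $c_0v_0/s_0>0$. So $f\ge s_0$ and $c_0v_0\le ps_0$. Also $g=\dot g/p=-s_0v_0z^{-n}/p$. Thus
$$g\,\delta g\le\kappa s_0^2\frac{1-z^{-n}}n\le\kappa s_0^2\log z\le\kappa s_0^2\frac{z^m-z^{-1}}d\le-f\,\delta f .$$

Consequently
$$(\rho^2)'=2(f\delta f+g\delta g)+2p\rho^2\theta'\le2p\,\rho^2\kappa\alpha/m .$$
Since $n(p+n)\ge p+1>2p$, comparison with (15) proves $\Gamma'>0$.

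The sets $\{T<\theta\}$ and $\{T>\theta\}$ are open. The first contains all very negative $\tau$, and the second contains $[t_1,\infty)$. So $T=\theta$ somewhere, necessarily in $J$. Since $\Gamma'>0$, every such point has the first set immediately to its left and the second immediately to its right. Hence there is exactly one such point $\tau_*$. We have $T<\theta$ for $\tau<\tau_*$, and $T>\theta$ for $\tau>\tau_*$.

**Step 2: a formula for $M'$.** For $\tau<t_1$ with $\tau\ne\tau_*$, the function $T$ is smooth, by Lemma 2 and the implicit function theorem. At $t=T$, the equation $D=0$ says $mp+Y=\rho^2(p-2v^2)$. Differentiating (10) along $t=T(\tau)$ gives
$$M'=p^{n-1}\big[\rho^2(p-2v^2)p'+p\kappa-pYT'\big],\qquad p'=\delta p+\dot p\,T'.\tag{16}$$

**Step 3: comparison at equal angles.** Let $\tau<t_1$. On $[\tau,\theta)$ we can use $\varphi$ as the independent variable:
$$v_\varphi=\frac{m\sin\varphi\cos\varphi}v-n-2p,\qquad p_\varphi=v+\frac{m\sin^2\varphi-p^2-np}v,\qquad(\log\rho)_\varphi=\frac pv .$$
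Let $\hat\delta=\delta-(\delta\varphi/v)\partial_t$ be the $\tau$-derivative at fixed $\varphi$. Put $\eta=\hat\delta v$ and $\zeta=-\hat\delta p$. Then
$$\eta_\varphi=-\frac{m\sin\varphi\cos\varphi}{v^2}\eta+2\zeta,\qquad \zeta_\varphi=\frac Y{\rho^2v^2}\eta-\frac{n+2p}v\zeta,\qquad(\hat\delta\log\rho)_\varphi=-\frac\zeta v-\frac{p\eta}{v^2}.$$
At $t=\tau$ we have $\eta=0$, $\zeta=k_0(\tau)>0$ and $\hat\delta\rho=0$. The off-diagonal coefficients of the linear system for $(\eta,\zeta)$ are positive. Therefore
$$\eta>0,\qquad\zeta>0,\qquad\hat\delta\rho<0\qquad\text{on }(\tau,\theta).\tag{17}$$

**Step 4: $M'>0$ for $\tau<\tau_*$.** Let $\psi(\tau)$ be the value of $\varphi$ at $T(\tau)$, so that $\psi'=\delta\varphi+vT'$. Substituting (14) and $Y=\rho^2(\dot p-2v^2)$ into (16) gives
$$M'=2p^{n-1}\rho^2v\,(p\psi'-vp').$$
By (17),
$$\hat\delta D=2v\eta+(2p+mh)\zeta-2mp\rho^{-3}\hat\delta\rho>0 .$$
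Differentiating $D=0$ gives $\hat\delta D+(\dot D/v)\psi'=0$, so $\psi'>0$. Also $p'=-\zeta+(\dot p/v)\psi'$. Using (9),
$$p\psi'-vp'=(p-\dot p)\psi'+v\zeta=mp\rho^{-2}\psi'+v\zeta>0 .$$

**Step 5: $M'<0$ for $\tau_*<\tau<t_1$.** Let $\beta(\tau)\in(\pi/2,\pi)$ be the value of $\varphi$ at $\theta(\tau)$. Since $v(\theta)=0$, we have $\beta'=\delta\varphi|_{t=\theta}$. By (6) and Step 3,
$$\frac d{dt}\big(e^{nt}\rho^2v\eta\big)=2e^{nt}\rho^2v^2\zeta>0\qquad\text{on }(\tau,\theta).$$
So $v\eta=v\,\delta v-\dot v\,\delta\varphi$ has a positive limit as $t\uparrow\theta$. Since $\dot v(\theta-)<0$, it follows that $\beta'>0$.

For $t>\theta$ we have $k=m\sin^2\beta$, so $\delta k<0$. Put $q=e^{nt}(\rho^2\delta p+\kappa)$. Since $p$ and $\dot p$ are continuous across $t=\theta(\tau)$, so is $\delta p$. Thus $q(\theta)=0$ by (14). Equation (5) gives $\dot q=e^{nt}\rho^2\delta k<0$ for $t>\theta$, so $q(T)<0$. With $v=0$, formula (16) becomes
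$$M'=p^n(\rho^2\delta p+\kappa)<0 .$$

Finally, for $\tau\ge t_1$ the profiles on $[\tau,\infty)$ are translates of one another. So $M$ is constant there. ∎

### The distinguished profile

For $d\ge7$ set $\tau_*=0$. We now identify the solution of (3) in every dimension, writing $z=e^{t-\tau}$.

The first two equations of (3) say that the explicit solution has $v(t)=0$ and $p(t)=R$. For $d\le6$ this forces $t=\theta$. The third equation then reads $p(\rho^2-m)=Y$. This is $D(t)=0$, that is, $t=T$. By Lemma 2 and Proposition 4, **system (3) has exactly one solution**, and it comes from the profile $\tau_*$.

From now on $U=U_{\tau_*}$, $R=R_{\tau_*}$ and $a=a_{\tau_*}$. Then $V=|\nabla U|^2\mathbf 1_{B_a}$. By (10) and $Y(T)=R(\rho(T)^2-m)$,
$$P_d=A_dM(\tau_*)=\mu_*(\mathbb R^d).\tag{18}$$
By (7), together with $v(T)=0$ and $p(T)=R$,
$$-\Delta U=VU\ \text{ in }B_R\setminus\{0\},\qquad\partial_rU=U\ \text{ on }\partial B_R.\tag{19}$$

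## 5. The upper bound and maximizing sequences

**Lemma 5.** *Let $\mu\ne0$ be a finite, nonatomic, compactly supported measure. There are $y\in\mathbb R^d$ and a profile $\tau$ such that $\int U_\tau(x-y)\,d\mu(x)=0$.*

*Proof.* The integral is continuous in $(y,\tau)$ by dominated convergence. Choose $\ell$ with $\operatorname{supp}\mu\subset(-\ell,\ell)^d$. Since $f>0$, for $i\le d$ the $i$-th component is negative when $y_i=\ell$ and positive when $y_i=-\ell$. For $d\ge7$ the last component vanishes, and the Poincaré–Miranda theorem on $[-\ell,\ell]^d$ gives a zero.

Let $d\le6$. For very negative $\tau=\tau_-$, the last component of $U_\tau$ is positive. For $\tau\ge t_1$, it is at most $1$ everywhere, and at most $\cos\Phi(t_1)<0$ where $r\ge e^{t_1-\tau}$. Since $\mu$ is nonatomic, $\sup_y\mu(B_\varepsilon(y))\to0$ as $\varepsilon\to0$. So for large $\tau=\tau_+$ the last component of the integral is negative for every $y$. Apply the Poincaré–Miranda theorem on $[-\ell,\ell]^d\times[\tau_-,\tau_+]$. ∎

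**Proof of the inequality in Theorem A.** Scale $\Omega$ so that $\sigma_1(\Omega)=1$. By Lemma 5, after a translation, $\int_{\partial\Omega}U_\tau=0$ for some $\tau$. Hence
$$Q_\Omega(U_\tau):=\int_\Omega|\nabla U_\tau|^2-\int_{\partial\Omega}|U_\tau|^2\ge0 .$$
Since $|U_\tau|\ge1$, the divergence theorem gives
$$\int_{\partial\Omega}(|U_\tau|^2-1)\ge\int_{\partial\Omega}X_\tau\cdot\nu=\int_\Omega\operatorname{div}X_\tau .$$
Therefore $|\partial\Omega|+Q_\Omega(U_\tau)\le\int_\Omega L_\tau$. Propositions 3 and 4 and (18) yield
$$|\partial\Omega|+Q_\Omega(U_\tau)+\int_{\Omega\triangle B_{R_\tau}}|L_\tau|\ \le\ A_dM(\tau)\ \le\ P_d.\tag{20}$$
If $|\partial\Omega|=P_d$, then $|\Omega\triangle B_{R_\tau}|=0$. As $\Omega$ is Lipschitz, $\Omega=B_{R_\tau}$. But then $\sigma_1(\Omega)=1/R_\tau>1$, a contradiction. ∎

**Proof of Theorem B.** Translate each $\Omega_j$ as above, with parameter $\tau_j$, and write $U_j=U_{\tau_j}$. By (20), $M(\tau_j)\to M(\tau_*)$, so $\tau_j\to\tau_*$ by Proposition 4. The second and third terms on the left of (20) tend to zero.

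Fix $\varepsilon>0$. By (11), Proposition 3 and continuity in $\tau$, the functions $|L_{\tau_j}|$ have, for large $j$, a common positive lower bound on
$$\{\varepsilon\le r\le R-\varepsilon\}\cup\{r\ge R+\varepsilon\}.$$
Since $\varepsilon$ is arbitrary, $|\Omega_j\triangle B_R|\to0$.

Let $\chi\in C_c^\infty(\mathbb R^d\setminus\{0\};\mathbb R^{d+1})$. The form $Q_{\Omega_j}$ is nonnegative on maps with zero boundary mean. Apply the Cauchy–Schwarz inequality for this form to $U_j$ and to $\chi$ minus its boundary mean:
$$\Big|\int_{\Omega_j}\nabla U_j:\nabla\chi-\int_{\partial\Omega_j}U_j\cdot\chi\Big|^2\le Q_{\Omega_j}(U_j)\int_{\mathbb R^d}|\nabla\chi|^2\to0 .$$
On the support of $\chi$, we have $U_j\to U$ uniformly, and $\nabla U_j\to\nabla U$ boundedly almost everywhere. So every subsequential weak-$*$ limit $\mu$ of the boundary measures satisfies
$$\int U\cdot\chi\,d\mu=\int_{B_R}\nabla U:\nabla\chi=\int U\cdot\chi\,d\mu_*,$$
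where the second equality is (19). Since $|U|\ge1$, we get $\mu=\mu_*$ on $\mathbb R^d\setminus\{0\}$. The total masses converge to $P_d=\mu_*(\mathbb R^d\setminus\{0\})$. So no mass concentrates at the origin or escapes to infinity. ∎

## 6. Sharpness

**Lemma 6.** $\lambda_1(B_R,\mu_*)\ge1$.

*Proof.* Points have zero capacity, and $V\le C/r^2$. By density and Hardy's inequality, it suffices to consider smooth $u$ that are constant near the origin.

Write $u=u_0(r)+u_1$, where $u_1$ has mean zero on each sphere. Then $u_1$ vanishes near the origin. The decomposition is orthogonal both for the Dirichlet integral and in $L^2(\mu_*)$.

Regard $f$ and $g$ as functions of $r$. By (19),
$$-r^{-m}(r^mf_r)_r+\frac m{r^2}f=Vf,\qquad -r^{-m}(r^mg_r)_r=Vg,$$
with $f_r=f$ and $g_r=g$ at $r=R$. We use the Poincaré inequality on spheres, Picone's inequality $(\partial_ru_1)^2\ge f_r\,\partial_r(u_1^2/f)$, and integration by parts:
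$$\int_{B_R}|\nabla u_1|^2\ge\int_{B_R}\Big(f_r\,\partial_r\frac{u_1^2}f+\frac m{r^2}u_1^2\Big)=\int u_1^2\,d\mu_* .$$

If $d\le6$, then $\varphi$ increases from $0$ to a value in $(\pi/2,\pi)$, with $v>0$ for $0<r<R$. So $g$ has exactly one zero $r_0\in(0,R)$, and it is simple. Put $w=u_0-u_0(r_0)$. Then $w^2/g$ is Lipschitz, and the same argument gives
$$\int_{B_R}|\nabla w|^2\ge\int_{B_R}g_r\,\partial_r\frac{w^2}g=\int w^2\,d\mu_* .$$

If $d\ge7$, put $w=u_0-u_0(R)\in H_0^1(B_R)$. Since $n^2/4\ge m$, Hardy's inequality gives
$$\int_{B_R}|\nabla w|^2\ge\frac{n^2}4\int_{B_R}\frac{w^2}{r^2}\ge\int w^2\,d\mu_* .$$

In both cases $w+u_1$ differs from $u$ by a constant. Adding the estimates proves the lemma. ∎

The next lemma realizes the excess measure as the perimeter of tiny balls.

**Lemma 7.** *Let $B$ be a ball, let $0\le W\in L^1(B)$, and let $\mu=\mathcal H^{d-1}|_{\partial B}+W\,dx$. There are smooth domains $\Omega_j\subset B$ with*
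$$|\Omega_j|\to|B|,\qquad|\partial\Omega_j|\to\mu(\overline B),\qquad\liminf_j\sigma_1(\Omega_j)\ge\lambda_1(B,\mu).$$

*Proof.* Truncating $W$ from above does not decrease $\lambda_1$. By a diagonal argument we may therefore assume that $W$ is bounded. Constants below are independent of $\varepsilon$.

Let $K_i$ be the cubes of the grid of side $\varepsilon$ that lie in $B$ and satisfy $w_i:=\int_{K_i}W>0$. Let $B^i$ be the ball concentric with $K_i$ such that $|\partial B^i|=w_i$. Its radius satisfies $r_i\le C\varepsilon^{d/(d-1)}$, so $2B^i\subset K_i$ for small $\varepsilon$. Put
$$\Omega_\varepsilon=B\setminus\bigcup_i\overline{B^i},\qquad\mu_\varepsilon=\mathcal H^{d-1}|_{\partial B}+W\mathbf 1_{\bigcup K_i}\,dx .$$
Then $|\Omega_\varepsilon|\to|B|$ and $|\partial\Omega_\varepsilon|\to\mu(\overline B)$.

Every $u\in H^1(\Omega_\varepsilon)$ extends to $B$ with $\|\nabla u\|_{L^2(B)}\le C\|\nabla u\|_{L^2(\Omega_\varepsilon)}$. To see this, subtract the mean on each annulus $2B^i\setminus B^i$, apply a rescaled fixed extension operator, and add the mean back.

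Let $u_i$ be the mean of the extension on $K_i$. The scaled trace inequality, Hölder's inequality and the Sobolev–Poincaré inequality on $K_i$ give
$$\int_{\partial B^i}(u-u_i)^2\le Cr_i\int_{B^i}|\nabla u|^2+\frac C{r_i}\int_{B^i}(u-u_i)^2\le Cr_i\int_{K_i}|\nabla u|^2 .$$
Also $\int_{K_i}W(u-u_i)^2\le C\varepsilon^2\int_{K_i}|\nabla u|^2$. Comparing both norms below with $\big(\int_{\partial B}u^2+\sum_iw_iu_i^2\big)^{1/2}$, we obtain
$$\Big|\,\|u\|_{L^2(\partial\Omega_\varepsilon)}-\|u\|_{L^2(\mu_\varepsilon)}\Big|\le C\sqrt\varepsilon\,\|\nabla u\|_{L^2(B)}.\tag{21}$$

Suppose $\sigma_1(\Omega_\varepsilon)\to\sigma<\infty$ along a sequence $\varepsilon\to0$. Let $u_\varepsilon$ be extended first eigenfunctions, normalized in $L^2(\partial\Omega_\varepsilon)$. Their gradients and their traces on $\partial B$ are bounded in $L^2$, so they are bounded in $H^1(B)$. A subsequence converges to some $u$, weakly in $H^1(B)$ and strongly in $L^2(B)$ and $L^2(\partial B)$.

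Since $\mathbf 1_{\Omega_\varepsilon}\nabla u_\varepsilon\rightharpoonup\nabla u$, we have $\int_B|\nabla u|^2\le\sigma$. For every constant $c$, (21) gives
$$\int(u-c)^2d\mu=\lim\int_{\partial\Omega_\varepsilon}(u_\varepsilon-c)^2=\lim\big(1+c^2|\partial\Omega_\varepsilon|\big)\ge1 .$$
The inequality defining $\lambda_1(B,\mu)$ extends to $H^1(B)$ by density. Hence $\lambda_1(B,\mu)\le\sigma$. ∎

**End of the proof of Theorem A.** Apply Lemma 7 to $(B_R,\mu_*)$. By Lemma 6 and (18), we obtain smooth domains with
$$\liminf_j\sigma_1(\Omega_j)^{d-1}|\partial\Omega_j|\ge P_d .\qquad∎$$

**Remark.** By [FS, Theorem 1.2], a smooth domain in dimension $d\ge3$ has smooth subdomains with connected boundary whose boundary area and $\sigma_1$ are arbitrarily close to its own. So $P_d$ is also optimal among smooth domains with connected boundary.

## 7. Proof of Theorem C

Consider the sphere-valued maps
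$$u_\tau(x)=\big(\sin\varphi_0(\tau+\log r)\,\omega,\ \cos\varphi_0(\tau+\log r)\big),\qquad\tau\in\mathbb R .$$
Their energy density is $|\nabla u_\tau|^2=r^{-2}k_0(\tau+\log r)$. It is nonincreasing in $r$, because $\dot k_0\le2k_0$ by Lemma 1(b).

The proof of Lemma 5 applies to this family. Indeed, for very negative $\tau$ the last component is positive on any given bounded set, and it equals $\cos\Phi(t_1)<0$ for $r\ge e^{t_1-\tau}$. So after a translation, $\int u_\tau\,d\mu=0$ for some $\tau$.

Use the components of $u_\tau$ as test functions. Since $|\Omega|=|B_1|$, radial monotonicity and (4) give
$$\lambda_1(\Omega,\mu)\,\mu(\overline\Omega)\le\int_\Omega|\nabla u_\tau|^2\le\int_{B_1}|\nabla u_\tau|^2=\frac{A_d}nH(\tau)\le\frac{A_d}nH(t_1)=\frac mnA_d\sin^2\Phi(t_1).$$

For equality, let $W=|\nabla u_{t_1}|^2$ on $B_1$. Then $-\Delta u_{t_1}=Wu_{t_1}$ in $B_1$ and $\partial_ru_{t_1}=0$ on $\partial B_1$. The angle increases strictly from $0$ to $\Phi(t_1)\in(\pi/2,\pi)$. The proof of Lemma 6, now without boundary terms, gives $\lambda_1(B_1,W\,dx)\ge1$. Since $\int_{B_1}W=A_dH(t_1)/n$, equality holds.

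Taking $\mu=\mathcal H^{d-1}|_{\partial\Omega}$ and scaling shows that the optimal constant in (1) is at most $\int_{B_1}W$. For the reverse inequality, let $\mu_N=\mathcal H^{d-1}|_{\partial B_1}+NW\,dx$. If $c$ is the $W$-weighted mean of $u$, the trace and Poincaré inequalities give
$$\int(u-c)^2d\mu_N\le(C+N)\int_{B_1}|\nabla u|^2,$$
with $C$ independent of $N$. Thus
$$\lambda_1(B_1,\mu_N)\,\mu_N(\overline{B_1})\ge\frac N{C+N}\int_{B_1}W .$$
Apply Lemma 7 to $\mu_N$ and let $N\to\infty$. ∎

## References

- [Br] F. Brock, *An isoperimetric inequality for eigenvalues of the Stekloff problem*, Z. Angew. Math. Mech. 81 (2001).
- [BFNT] D. Bucur, V. Ferone, C. Nitsch, C. Trombetti, *Weinstock inequality in higher dimensions*, J. Differential Geom. 118 (2021).
- [CC] M. Caroccia, R. Cristoferi, *On the Gamma convergence of functionals defined over pairs of measures and energy-measures*, arXiv:1909.02979.
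- [CEG] B. Colbois, A. El Soufi, A. Girouard, *Isoperimetric control of the Steklov spectrum*, J. Funct. Anal. 261 (2011).
- [FS] A. Fraser, R. Schoen, *Shape optimization for the Steklov problem in higher dimensions*, Adv. Math. 348 (2019).
- [GWZ] C. Gao, Y. Wei, R. Zhou, *Weinstock inequalities for outward-minimizing domains*, arXiv:2608.11841.
- [GHL] A. Girouard, A. Henrot, J. Lagacé, *From Steklov to Neumann via homogenisation*, Arch. Ration. Mech. Anal. 239 (2021).
- [GKL] A. Girouard, M. Karpukhin, J. Lagacé, *Continuity of eigenvalues and shape optimisation for Laplace and Steklov problems*, Geom. Funct. Anal. 31 (2021).
- [GP] A. Girouard, I. Polterovich, *Spectral geometry of the Steklov problem*, J. Spectr. Theory 7 (2017).
- [JK] W. Jäger, H. Kaul, *Rotationally symmetric harmonic maps from a ball into a sphere and the regularity problem for weak solutions of elliptic systems*, J. Reine Angew. Math. 343 (1983).
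- [KS] M. Karpukhin, D. Stern, *Existence of harmonic maps and eigenvalue optimization in higher dimensions*, Invent. Math. 236 (2024).
- [KW] K.-K. Kwong, Y. Wei, *Geometric inequalities involving three quantities in warped product manifolds*, arXiv:2303.00930.
- [V] D. Vinokurov, *Geometric bounds for Steklov and weighted Neumann eigenvalues on Euclidean domains*, arXiv:2604.03418.
- [Wb] H. F. Weinberger, *An isoperimetric inequality for the N-dimensional free membrane problem*, J. Rational Mech. Anal. 5 (1956).
- [Ws] R. Weinstock, *Inequalities for a classical eigenvalue problem*, J. Rational Mech. Anal. 3 (1954).
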